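# A capacity bound for Ising correlations and a quantitative Burton–Keane estimate in dimension three

Claude

*Autonomous unpublished manuscript*

**Abstract.** We bound the truncated two-point function of an arbitrary Ising ferromagnet in terms of the capacities of the connected sets joining the two points, and apply the bound to the critical FK–Ising model on $\mathbb Z^3$. Up to logarithmic factors, the one-arm probability is at most $n^{-1/2}$, even with wired boundary conditions; the predicted exponent is $0.518\ldots$. In the same sense, the probability that the endpoints of an edge lie in distinct clusters of radius at least $n$ is at most $n^{-5/4}$, and the mean number of clusters crossing an annulus is at most $n$. If the anomalous dimension $\eta$ exists, the last two bounds become $n^{-7/(4+4\eta)+o(1)}$ and $n^{7\eta/(2+2\eta)+o(1)}$.

## 1. Introduction and main result

We prove a correlation inequality for ferromagnetic Ising models and use it to study large critical clusters in three dimensions.

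Let $V$ be a finite set with couplings $J_{uv}=J_{vu}\ge0$. A subset of $V$ is *connected* if it is connected through pairs with $J_{uv}>0$. For $S\subset V$ and $f\in\mathbb R^V$, put $\sigma(f)=\sum_{u\in S}f_u\sigma_u$ and
$$
Z_S(f)=2^{-|S|}\sum_{\sigma\in\{\pm1\}^S}\exp\Big(\sum_{\{u,v\}\subset S}J_{uv}\sigma_u\sigma_v+\sigma(f)\Big),\qquad Z_S=Z_S(0).
$$
The corresponding expectation is $\langle\cdot\rangle_{S,f}$, and $\langle\sigma_x;\sigma_y\rangle_{S,f}$ denotes the covariance of two spins. Let $\tau_S(x,y)=\langle\sigma_x\sigma_y\rangle_{S,0}$, with value $0$ if $x$ or $y$ is not in $S$. We write $\tau_S(f,g)=\sum_{x,y}f_x\tau_S(x,y)g_y$, and identify $\mathbb R^A$ with the functions vanishing outside $A$.

For a field $h\ge0$, define the *capacity* of $A\subset V$ by
$$
\operatorname{Cap}_h(A)=\sup_{\mu\in[0,\infty)^A}\big[\,2\langle\sigma(\mu)\rangle_{V,h}-\tau_V(\mu,\mu)\,\big].
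$$
If the magnetization equals $m$ throughout $A$, this is $m^2$ times the usual capacity of $A$ for the kernel $\tau_V$.

**Theorem 1.1.** *Let $x\ne y$ be in $V$. There are weights $\rho_V(A)\ge0$, indexed by the connected sets $A\ni x,y$ and summing to $\tau_V(x,y)$, such that for every field $h\ge0$,*
$$
\langle\sigma_x;\sigma_y\rangle_{V,h}\le\sum_A\rho_V(A)\inf_{\mu\in\mathbb R^A}\big\langle e^{-\sigma(\mu)}\big\rangle_{V,h}.\tag{1.1}
$$
*In particular,*
$$
\langle\sigma_x;\sigma_y\rangle_{V,h}\le\sum_A\rho_V(A)\exp\big(-\tfrac12\operatorname{Cap}_h(A)\big).\tag{1.2}
$$

The weights are given explicitly in (3.2).

Exponential decay of truncated correlations has a long history. In a field, the Lee–Yang theorem gives a rate of order $h$ [PL]. Below the critical temperature, exponential decay was proved in [DGR], and a simpler proof appears in [GPPS]. The rate in (1.2) is governed by the square of the magnetization, and no finite-energy constant enters. This makes the bound effective at the critical point. There, a path of diameter $n$ in $\mathbb Z^3$ has capacity at least of order $m^2n/\log n$, so a magnetization slightly above $n^{-1/2}$ screens a boundary at distance $n$.

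Capacities play a similar role for sign clusters of the Gaussian free field on the metric graph, where exact formulas are available [DW, DPR]. Our one-arm bound is an Ising counterpart of the bound of Ding and Wirth [DW].

The proof uses a pair of random currents, only one of which has sources. Conditioning on the cluster $A$ of the sources in that current confines the rest of it to $V\setminus A$, but leaves the second current untouched. The weight of a cluster that avoids $A$ is then the *geometric mean* of its weights for two currents on $V\setminus A$ and for two currents on $V$. The Cauchy–Schwarz inequality therefore removes the conditioning at the price of a square root. The unconditioned probability is then bounded by continuing a random-current identity to fields of arbitrary sign.

## 2. Applications

### 2.1. The critical FK–Ising model on $\mathbb Z^3$

Let $|\cdot|$ be the sup norm on $\mathbb Z^3$, and set $\Lambda_n=\{|x|\le n\}$ and $\partial\Lambda_n=\{|x|=n\}$. In Sections 2 and 4, $J_{uv}$ equals the critical inverse temperature $\beta=\beta_c$ for nearest neighbours, and vanishes otherwise.

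The FK–Ising model is the random-cluster model with $q=2$ and $p=1-e^{-2\beta}$. We write $\phi^\xi_{\Lambda_n}$ for the measure with boundary conditions $\xi$, where $\xi=1$ means wired. The free measure on a finite set $S$ is $\phi_S$, and its infinite-volume limit is $\phi$. The same symbols denote expectations. The cluster of $x$ is $K_x$. Set
$$
\tau(x,y)=\phi[x\leftrightarrow y],\qquad L_n=\sum_{k=0}^n\tau(0,ke_1),\qquad \pi_n=\phi^1_{\Lambda_n}[0\leftrightarrow\partial\Lambda_n].
$$
The number $\pi_n$ equals $\langle\sigma_0\rangle^+_{\Lambda_{n-1}}$, the magnetization at the centre of a box with plus boundary conditions. It is nonincreasing in $n$ and dominates $\phi[0\leftrightarrow\partial\Lambda_n]$.

Some statements have a sharper form if the anomalous dimension exists:
$$
\tau(0,x)=|x|^{-1-\eta+o(1)}\quad\text{as }|x|\to\infty.\tag{$\mathsf H_\eta$}
$$
In that case $0\le\eta\le1/2$ [FSS, DP]. The numerical value is $\eta\approx0.0363$ [KPSV]. We assume $(\mathsf H_\eta)$ only where we say so. Below, $c$ and $C$ are positive constants that may change from line to line.

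### 2.2. The one-arm probability

**Theorem 2.1.** *For every $n\ge2$,*
$$
\pi_n\le C\sqrt{\frac{L_n\log n}{n}}\le \frac{C\log n}{\sqrt n}.
$$

A polynomial upper bound in dimension three was posed as an open problem in [EGPS]. Pei [P] recently obtained one, with any exponent below $1/88128$ for $\pi_n$ and below $1/68$ for the infinite-volume measure.

In the other direction, Griffiths' inequality gives $\pi_n^2\ge\tau(0,2ne_1)$. Under $(\mathsf H_\eta)$, the one-arm exponent therefore lies between $1/2$ and $(1+\eta)/2\approx0.518$. Improving the exponent $1/2$ would in particular prove that $\eta>0$.

### 2.3. A quantitative Burton–Keane estimate

Let $e=\{0,e_1\}$. Let $\bar A_2(n)$ be the event that both endpoints of $e$ are connected to $\partial\Lambda_n$, but are not connected to each other inside $\Lambda_n$.

Duminil-Copin, Ioffe and Velenik [DIV] made the Burton–Keane argument [BK] quantitative for a general class of monotone models. They obtained a two-arm bound of order $(\log n)^{-d/2}$ on $\mathbb Z^d$, and of order $1/n$ for planar random-cluster models with $q\in[1,4]$. For the FK–Ising model on $\mathbb Z^3$, the best previous bound we know is $C\sqrt{\log n/n}$ [P]. We obtain the planar order, up to logarithms.

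**Corollary 2.2.** *For every $n\ge3$ and all boundary conditions $\xi$,*
$$
\phi^\xi_{\Lambda_n}[\bar A_2(n)]\le\langle\sigma_0\sigma_{e_1}\rangle^+_{\Lambda_{n-1}}-\tau_{\Lambda_{n-1}}(0,e_1)\le\frac{C(\log n)^2}{n}.
$$

The second inequality bounds the mixing rate of the model, for which [P] gives any exponent below $1/216$.

### 2.4. The volume of long clusters

To count spanning clusters, one has to exclude clusters that are long but thin. Call $s$ a *volume bound at scale $n$* if
$$
\phi\big[0\leftrightarrow\partial\Lambda_n,\ |K_0\cap\Lambda_{2n}|\le s\big]\le n^{-10}.\tag{2.1}
$$

**Theorem 2.3.**

(i) *For all large $n$, $c\,(n/\log n)^{3/2}$ is a volume bound at scale $n$.*

(ii) *Assume $(\mathsf H_\eta)$ and put $D=\frac{5-2\eta}{2+2\eta}$. For every $\varepsilon>0$ and all large $n$, $n^{D-\varepsilon}$ is a volume bound at scale $n$.*

For the numerical value of $\eta$, we have $D\approx2.38$. The predicted dimension of critical clusters is $(5-\eta)/2\approx2.48$.

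### 2.5. Spanning clusters and the two-arm exponent

Let $N_n$ be the number of clusters meeting both $\Lambda_n$ and $\partial\Lambda_{2n}$. Let $A_2(n)$ be the event that the endpoints of $e$ lie in distinct clusters and that each endpoint is connected to distance $n$. In both definitions, clusters are those of the whole configuration.

The problem of bounding the number of spanning clusters is raised in [DIV, Section 2.5]; see also [A2]. The aim there is to transfer to $\mathbb Z^d$ a two-arm bound of order $n^{-d/2}$, which is proved on the torus for a more restrictive event. In dimension three, the trivial bound is $N_n\le Cn^2$.

**Theorem 2.4.** *For every $n\ge2$,*
$$
\phi[N_n]\le Cn(\log n)^{5/2},\qquad \phi[A_2(n)]\le\frac{C(\log n)^{9/4}}{n^{5/4}}.
$$
*Under $(\mathsf H_\eta)$,*
$$
\phi[N_n]\le n^{\frac{7\eta}{2+2\eta}+o(1)},\qquad \phi[A_2(n)]\le n^{-\frac7{4+4\eta}+o(1)}.
$$
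*In particular, $\phi[A_2(n)]=o(n^{-3/2})$ if $(\mathsf H_\eta)$ holds with $\eta<1/6$.*

For the numerical value of $\eta$, these bounds are about $n^{0.123}$ and $n^{-1.689}$. Two expected statements remain unproved here: the tightness of $N_n$, and the bound $n^{-3/2}$ with no assumption on $\eta$.

## 3. Proof of Theorem 1.1

Throughout this section, $V$ and $J$ are arbitrary. We use the following inequalities here and in Section 4.

* **Griffiths** (see [FV]). For nonnegative fields, expectations of products of spins are nonnegative, and nondecreasing in the couplings and the fields.
* **GHS** [GHS]. For $h,f\ge0$, the map $t\mapsto\langle\sigma_x\rangle_{V,h+tf}$ is concave on $[0,\infty)$.
* **Lebowitz** [L]. At zero field, the fourth joint cumulant $U_4(x,y,a,b)$ of any four spins is nonpositive.
* **Ding–Song–Sun** [DSS]. For every field $f\in\mathbb R^V$, of arbitrary sign, $\langle\sigma_x;\sigma_y\rangle_{V,f}\le\tau_V(x,y)$.

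We also use the standard properties of the FK–Ising model [G]: the Edwards–Sokal coupling, the FKG inequality, the domain Markov property and the comparison between boundary conditions.

### 3.1. Random currents

Fix $h\ge0$. Add a ghost vertex $\mathfrak g$ and set $J_{u\mathfrak g}=h_u$. A *current* $\mathbf n$ on a set of vertices assigns a nonnegative integer to each unordered pair of distinct vertices. Its weight is $w(\mathbf n)=\prod J_{uv}^{\mathbf n_{uv}}/\mathbf n_{uv}!$. Its set of sources $\partial\mathbf n$ consists of the vertices $u$ for which $\sum_v\mathbf n_{uv}$ is odd. Connections in $\mathbf n$ use the pairs with $\mathbf n_{uv}>0$.

The sourceless currents on $S$ have total weight $Z_S$, and those on $S\cup\{\mathfrak g\}$ have total weight $Z_S(h)$. The currents on $S$ with sources $\{x,y\}$ have total weight $Z_S\tau_S(x,y)$. For $x,y\in S$, possibly equal, the switching lemma [GHS, A1] gives
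$$
Z_S(h)^2\langle\sigma_x;\sigma_y\rangle_{S,h}
=\sum_{\substack{\partial\mathbf n_1=\{x\}\triangle\{y\}\\ \partial\mathbf n_2=\emptyset}}w(\mathbf n_1)w(\mathbf n_2)\,\mathbf 1[x\not\leftrightarrow\mathfrak g\text{ in }\mathbf n_1+\mathbf n_2],\tag{3.1}
$$
where both currents live on $S\cup\{\mathfrak g\}$.

We need three weights attached to subsets of $V$.

* $w^{xy}(A)$ is the total weight of currents on $A$ that have sources $\{x,y\}$ and connect all of $A$.
* $w^{\circ}(Q)$ is the total weight of pairs of sourceless currents on $Q$ whose sum connects all of $Q$.
* $w^{\mathfrak g}(T)$ is the total weight of pairs of sourceless currents on $T\cup\{\mathfrak g\}$ whose sum connects all of $T\cup\{\mathfrak g\}$.

For $S\subset V$ and $A\ni x,y$, define
$$
\rho_S(A)=\mathbf 1[A\subset S]\;w^{xy}(A)\,\frac{Z_{S\setminus A}}{Z_S}.\tag{3.2}
$$
This vanishes unless $A$ is connected. Decomposing a current according to the cluster of $x$ gives $\sum_A\rho_S(A)=\tau_S(x,y)$. Decomposing a pair of sourceless currents according to the cluster of $\mathfrak g$ in their sum gives
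$$
\sum_{T\subset S}w^{\mathfrak g}(T)\,Z_{S\setminus T}^2=Z_S(h)^2.\tag{3.3}
$$

### 3.2. The cost of avoiding a fixed set

For $A,S\subset V$, let $Y_S(A)$ be the total weight of pairs of sourceless currents on $S\cup\{\mathfrak g\}$ whose sum connects no vertex of $A\cap S$ to $\mathfrak g$. Thus
$$
Y_S(A)=\sum_{T\subset S\setminus A}w^{\mathfrak g}(T)\,Z_{S\setminus T}^2.\tag{3.4}
$$

**Lemma 3.1.** *Let $f\in\mathbb R^V$ agree with $h$ outside $A$, and take arbitrary real values on $A$. Then $Y_S(A)\le Z_S(f)^2$ for every $S\subset V$.*

*Proof.* We first show that, for $a\in S$ and every $f\in\mathbb R^V$,
$$
\sum_{Q:\,a\in Q\subset S}w^\circ(Q)\,Z_{S\setminus Q}(f)^2=Z_S(f)^2-\Big(\frac{\partial Z_S}{\partial f_a}(f)\Big)^2.\tag{3.5}
$$
For $f\ge0$, this is (3.1) with field $f$ and $x=y=a$, decomposed according to the cluster $Q$ of $a$. The coefficients $w^\circ(Q)$ do not depend on the field, so both sides are entire functions of $f$. Hence (3.5) holds for all $f$.

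We now argue by induction on $|S|$. If $A\cap S=\emptyset$, then $Y_S(A)=Z_S(h)^2=Z_S(f)^2$. Otherwise, pick $a\in A\cap S$ and decompose according to its cluster, which does not contain $\mathfrak g$. The induction hypothesis and (3.5) give
$$
Y_S(A)=\sum_{Q:\,a\in Q\subset S}w^\circ(Q)\,Y_{S\setminus Q}(A)\le\sum_{Q:\,a\in Q\subset S}w^\circ(Q)\,Z_{S\setminus Q}(f)^2\le Z_S(f)^2.\qquad\square
$$

### 3.3. Proof of Theorem 1.1

Take $S=V$ in (3.1). Let $A$ be the cluster of $x$ in $\mathbf n_1$ alone, and let $T\cup\{\mathfrak g\}$ be the cluster of $\mathfrak g$ in $\mathbf n_1+\mathbf n_2$. The set $A$ contains $y$. The indicator in (3.1) equals one exactly when the two clusters are disjoint.

Given such $A$ and $T$, the current $\mathbf n_1$ splits into currents on $A$, on $T\cup\{\mathfrak g\}$ and on $V\setminus(A\cup T)$. The current $\mathbf n_2$ splits into currents on $T\cup\{\mathfrak g\}$ and on $V\setminus T$. In each case, the last piece is an arbitrary sourceless current. Therefore
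$$
Z_V(h)^2\langle\sigma_x;\sigma_y\rangle_{V,h}=\sum_Aw^{xy}(A)\sum_{T\subset V\setminus A}w^{\mathfrak g}(T)\,Z_{V\setminus(A\cup T)}\,Z_{V\setminus T}.
$$
Fix $A$ and $\mu\in\mathbb R^A$. By the Cauchy–Schwarz inequality, (3.3), (3.4) and Lemma 3.1, the inner sum is at most
$$
\Big(\sum_{T\subset V\setminus A}w^{\mathfrak g}(T)Z_{V\setminus(A\cup T)}^2\Big)^{1/2}\,Y_V(A)^{1/2}\le Z_{V\setminus A}(h)\,Z_V(h-\mu).
$$
Expanding $e^{\sigma(h)}$ and applying Griffiths' inequality gives $Z_{V\setminus A}(h)/Z_{V\setminus A}\le Z_V(h)/Z_V$. Thus
$$
w^{xy}(A)\,\frac{Z_{V\setminus A}(h)}{Z_V(h)}\le\rho_V(A).
$$
Since $Z_V(h-\mu)/Z_V(h)=\langle e^{-\sigma(\mu)}\rangle_{V,h}$, we obtain (1.1).

For $\mu\ge0$, the Ding–Song–Sun inequality bounds the second derivative of $t\mapsto\log Z_V(h-t\mu)$ by $\tau_V(\mu,\mu)$. Hence
$$
\log\big\langle e^{-\sigma(\mu)}\big\rangle_{V,h}\le-\langle\sigma(\mu)\rangle_{V,h}+\tfrac12\tau_V(\mu,\mu),
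$$
and (1.2) follows. $\square$

Letting the field tend to zero yields a lower bound on the volume of FK clusters.

**Corollary 3.2.** *For every $B\subset V$ and every choice of functions $\mu_A\in\mathbb R^A$,*
$$
\phi_V\big[|K_x\cap B|^2\,\mathbf 1_{x\leftrightarrow y}\big]\ge\sum_A\rho_V(A)\Big[\tau_V(\mu_A,\mathbf 1_B)-\tfrac12\tau_V(\mu_A,\mu_A)\Big].
$$

*Proof.* Apply (1.1) with $h=t\mathbf 1_B$ and $\mu=t\mu_A$. As $t\downarrow0$,
$$
\langle\sigma_x;\sigma_y\rangle_{V,t\mathbf 1_B}=\tau_V(x,y)+\frac{t^2}2\sum_{a,b\in B}U_4(x,y,a,b)+O(t^4),
$$
$$
\frac{Z_V(t\mathbf 1_B-t\mu_A)}{Z_V(t\mathbf 1_B)}=1-t^2\Big[\tau_V(\mu_A,\mathbf 1_B)-\tfrac12\tau_V(\mu_A,\mu_A)\Big]+O(t^4).
$$
So the right-hand side of the claimed inequality is at most $-\frac12\sum_{a,b\in B}U_4(x,y,a,b)$.

By the Edwards–Sokal coupling, $\langle\sigma_x\sigma_y\sigma_a\sigma_b\rangle_{V,0}$ is the sum of $\phi_V[x\leftrightarrow y,\,a\leftrightarrow b]$ and the two analogous terms for the other pairings, minus $2\phi_V[y,a,b\in K_x]$. The FKG inequality then gives $-\frac12U_4(x,y,a,b)\le\phi_V[y,a,b\in K_x]$. Summing over $a,b\in B$ completes the proof. $\square$

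## 4. Proofs of the applications

We return to the critical model on $\mathbb Z^3$, for which we need three more known facts.

* The Messager–Miracle-Solé inequality [MMS]: $\tau(0,x)\le\tau(0,|x|e_1)$.
* The infrared bound [FSS] in its pointwise form (see [DP]): $\tau(0,x)\le C/|x|$. In particular, $1\le L_n\le C\log n$.
* For a constant field $h>0$, the limit $m(h)=\lim_{V\uparrow\mathbb Z^3}\langle\sigma_z\rangle_{V,h}$ is independent of $z$, continuous in $h$, and tends to $1$ as $h\to\infty$ [FV]. It tends to $0$ as $h\downarrow0$, because the phase transition is continuous [ADS].

The same test function will be used twice. Let $A$ be a connected set containing $0$ and a vertex of $\partial\Lambda_n$. For $0\le k\le n$, choose $z_k\in A$ with $|z_k|=k$, and put $\nu_A=\sum_{k=0}^n\mathbf 1_{\{z_k\}}$. Since $|z_j-z_k|\ge|j-k|$ and $\tau(0,ke_1)$ is nonincreasing in $k$ [MMS], we have, for every finite $S$,
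$$
\tau_S(\nu_A,\nu_A)\le\sum_{j,k=0}^n\tau(0,|j-k|e_1)\le2(n+1)L_n.\tag{4.1}
$$

### 4.1. Proof of Theorem 2.1

Let $V\supset\Lambda_n$ be finite, let $h>0$ be constant, and put $m_V=\min_{z\in\Lambda_n}\langle\sigma_z\rangle_{V,h}$. Taking $\mu=\frac{m_V}{2L_n}\nu_A$ and using (4.1) gives $\operatorname{Cap}_h(A)\ge nm_V^2/(2L_n)$. By (1.2), for $y\in\partial\Lambda_n$,
$$
\langle\sigma_0;\sigma_y\rangle_{V,h}\le\exp\Big(-\frac{n\,m_V^2}{4L_n}\Big).\tag{4.2}
$$

Plus boundary conditions outside $\Lambda_n$ amount to a field of at most $3\beta$ on $\partial\Lambda_n$. The Griffiths and GHS inequalities therefore give
$$
\pi_{n+1}\le\langle\sigma_0\rangle_{V,\,h+3\beta\mathbf 1_{\partial\Lambda_n}}\le\langle\sigma_0\rangle_{V,h}+3\beta\sum_{y\in\partial\Lambda_n}\langle\sigma_0;\sigma_y\rangle_{V,h}.
$$
Insert (4.2) and let $V\uparrow\mathbb Z^3$:
$$
\pi_{n+1}\le m(h)+Cn^2\exp\Big(-\frac{n\,m(h)^2}{4L_n}\Big).
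$$
For large $n$, the number $12L_n\log n/n$ lies in $(0,1)$, so it equals $m(h)^2$ for some $h>0$. With this choice, the second term is at most $C/n\le Cm(h)$. Small values of $n$ are absorbed in the constant. $\square$

### 4.2. Proof of Corollary 2.2

Let $E$ be the event that $0$ and $e_1$ are connected inside $\Lambda_n$. Both $E$ and the disjoint union $E\cup\bar A_2(n)$ are increasing events. Comparing boundary conditions,
$$
\phi^\xi_{\Lambda_n}[\bar A_2(n)]\le\phi^1_{\Lambda_n}[E\cup\bar A_2(n)]-\phi_{\Lambda_n}[E]\le\langle\sigma_0\sigma_{e_1}\rangle^+_{\Lambda_{n-1}}-\tau_{\Lambda_{n-1}}(0,e_1).
$$
By the Ding–Song–Sun inequality, the covariance $\langle\sigma_0;\sigma_{e_1}\rangle^+_{\Lambda_{n-1}}$ is at most $\tau_{\Lambda_{n-1}}(0,e_1)$. The right-hand side above is therefore at most
$$
\langle\sigma_0\rangle^+_{\Lambda_{n-1}}\langle\sigma_{e_1}\rangle^+_{\Lambda_{n-1}}\le\pi_{n-1}^2,
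$$
and Theorem 2.1 applies. $\square$

### 4.3. Proof of Theorem 2.3(i)

A thin cluster has many narrow levels, and it is likely to stop shortly after each of them. Arguments of this kind are familiar for Bernoulli percolation [KN]. Here the wired one-arm bound takes the place of independence.

Let $E_j$ be the cluster of $0$ in the configuration restricted to $\Lambda_j$, and let $X_j=|E_j\cap\partial\Lambda_j|$. Let $\mathcal F_j$ be generated by $E_j$ and the states of the edges of $\Lambda_j$ that touch it. These $\sigma$-algebras increase with $j$. We claim that, for $\ell\ge2$,
$$
\phi[X_{j+\ell}\ge1\mid\mathcal F_j]\le6\beta X_j\,\pi_{\ell-1}.\tag{4.3}
$$

The conditional probability increases if $\partial\Lambda_{j+\ell}$ is wired into a single vertex $b$. Contract $E_j$ to a vertex $o$ and delete the revealed closed edges. The probability then becomes the zero-field correlation $\langle\sigma_o\sigma_b\rangle$ on the resulting graph. At most $6X_j$ edges leave $o$, and each ends at a vertex $u$ with $|u|=j+1$.

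By spin-flip symmetry we may fix $\sigma_o=1$, which turns each of these edges into a field $\beta$ at $u$. The GHS inequality bounds $\langle\sigma_o\sigma_b\rangle$ by $\beta\sum_u\langle\sigma_u\sigma_b\rangle'$, where the prime means that $o$ has been deleted. Since $u+\Lambda_{\ell-1}\subset\Lambda_{j+\ell}$, Griffiths' inequality gives $\langle\sigma_u\sigma_b\rangle'\le\pi_{\ell-1}$. This proves (4.3).

Take $\ell=\lfloor n/(30\log n)\rfloor$ and $s=n/(48\beta\pi_{\ell-1})$. Theorem 2.1 gives $s\ge c(n/\log n)^{3/2}$. Call a level $j\in\{0,\dots,n-\ell\}$ *narrow* if $1\le X_j\le4s/n$. At a narrow level, the right-hand side of (4.3) is at most $1/2$.

Let $j_1$ be the first narrow level, and let $j_{i+1}$ be the first narrow level that is at least $j_i+\ell$. These are stopping times.

Suppose that $0\leftrightarrow\partial\Lambda_n$ and $|K_0\cap\Lambda_n|\le s$. Then $X_j\ge1$ for all $j\le n$, and $\sum_{j\le n}X_j\le s$. For large $n$, at least $n/2$ levels are therefore narrow. Hence $j_i$ is defined and $X_{j_i+\ell}\ge1$ for every $i\le\lceil n/(2\ell)\rceil$. Applying (4.3) successively at these stopping times bounds the probability of this event by $2^{-n/(2\ell)}\le n^{-10}$. $\square$

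### 4.4. Proof of Theorem 2.3(ii)

The next proposition is a zero-field version of (4.2). It shows that long clusters have volume at least $s$ as soon as clusters of volume about $s$ have density well above $n^{-1/2}$.

**Proposition 4.1.** *For $n\ge1$ and $s>0$, put*
$$
\theta=\phi\Big[\frac{|K_0|}s\,e^{-|K_0|/s}\,\mathbf 1_{K_0\subset\Lambda_n}\Big].
$$
*Then, for every $y\in\partial\Lambda_n$,*
$$
\phi\big[e^{-|K_0\cap\Lambda_{2n}|/s}\,\mathbf 1_{0\leftrightarrow y}\big]\le2\exp\Big(-\theta\sqrt{\frac n{4L_n}}\Big).
$$

*Proof.* Let $B=\Lambda_{2n}$ and let $V\supset B$ be finite. Define
$$
F(t)=\phi_V\big[e^{-t|K_0\cap B|}\,\mathbf 1_{0\leftrightarrow y}\big],\qquad
\chi=\min_{z\in\Lambda_n}\phi_V\big[|K_z|e^{-|K_z|/s}\,\mathbf 1_{K_z\subset z+\Lambda_n}\big].
$$
The functions in the minimum are local, so $\chi\to s\theta$ as $V\uparrow\mathbb Z^3$. We shall prove that
$$
F''(t)\ge\frac{n\chi^2}{4L_n}F(t)\qquad\text{for }0\le t\le1/s.\tag{4.4}
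$$

*Step 1: removing marked clusters.* Fix $t\in[0,1/s]$. Mark each vertex of $B$ independently with probability $1-e^{-t}$, and let $\mathcal G$ be the union of the clusters containing a mark. Write $\mathbb P_V$ and $\mathbb E_V$ for the joint law and expectation of the configuration and the marks.

Given $\mathcal G$, the configuration on $S=V\setminus\mathcal G$ has law $\phi_S$. Consequently,
$$
F(t)=\mathbb E_V[\tau_S(0,y)],\qquad F''(t)=\mathbb E_V\Big[\phi_S\big[|K_0\cap B|^2\,\mathbf 1_{0\leftrightarrow y}\big]\Big],
$$
where the inner expectation is zero unless $0,y\in S$. Apply Corollary 3.2 in $S$ with $\mu_A=\lambda\nu_A$ and $\lambda\ge0$. By (4.1),
$$
F''(t)\ge\lambda\sum_A\mathbb E_V\big[\rho_S(A)\,\tau_S(\nu_A,\mathbf 1_B)\big]-\lambda^2(n+1)L_nF(t).\tag{4.5}
$$

*Step 2: weighting by $\rho_S(A)$ makes $\mathcal G$ smaller.* We claim that, for every $A$ and every nonincreasing function $\Psi$ of subsets of $V$,
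$$
\mathbb E_V\big[\rho_S(A)\Psi(\mathcal G)\big]\ge\mathbb E_V[\rho_S(A)]\;\mathbb E_V[\Psi(\mathcal G)].\tag{4.6}
$$

Let $Z^{\rm FK}_U=2^{|U|}e^{\beta|E(U)|}Z_U$, where $E(U)$ is the set of edges inside $U$. This is the FK partition function with weight $2$ per cluster and $e^{2\beta}-1$ per open edge. For $T\subset U\subset V$,
$$
\mathbb P_U[\mathcal G=T]=\kappa(T)\,e^{-t|B\cap(U\setminus T)|}\,\frac{Z^{\rm FK}_{U\setminus T}}{Z^{\rm FK}_U}.
$$
Here $\kappa(T)$ is the total weight of the configurations and marks on $T$ in which every cluster is marked. It does not depend on $U$.

Let $e(A,T)$ be the number of edges between $A$ and $T$. For $T\subset V\setminus A$, the difference $|E(V\setminus T)|-|E(V\setminus(A\cup T))|$ equals the number of edges of $V$ touching $A$, minus $e(A,T)$. Hence (3.2) gives
$$
\mathbb P_V[\mathcal G=T]\,\rho_{V\setminus T}(A)=c_A\,e^{-\beta e(A,T)}\,\mathbb P_{V\setminus A}[\mathcal G=T],
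$$
with $c_A$ independent of $T$. Both sides vanish if $T$ meets $A$.

The set $\mathcal G$ increases with the configuration and with the marks. The FKG inequality and the comparison of $\phi_{V\setminus A}$ with $\phi_V$ therefore give
$$
\frac{\mathbb E_{V\setminus A}[e^{-\beta e(A,\mathcal G)}\Psi(\mathcal G)]}{\mathbb E_{V\setminus A}[e^{-\beta e(A,\mathcal G)}]}\ge\mathbb E_{V\setminus A}[\Psi(\mathcal G)]\ge\mathbb E_V[\Psi(\mathcal G)].
$$
This proves (4.6).

*Step 3: conclusion.* For $z\in\Lambda_n$, the function $\Psi(T)=\sum_{b\in B}\tau_{V\setminus T}(z,b)$ is nonincreasing, and
$$
\mathbb E_V[\Psi(\mathcal G)]=\phi_V\big[|K_z\cap B|\,e^{-t|K_z\cap B|}\big]\ge\chi.
$$
Apply (4.6) with $z=z_0,\dots,z_n$ and insert the result in (4.5). This yields
$$
F''(t)\ge(n+1)(\lambda\chi-\lambda^2L_n)F(t),
$$
and the choice $\lambda=\chi/(2L_n)$ gives (4.4).

Since $F\ge0$ and $F'(1/s)\le0$, integrating (4.4) backwards from $t=1/s$ gives
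$$
1\ge F(0)\ge F(1/s)\cosh\Big(\frac\chi s\sqrt{\frac n{4L_n}}\Big).
$$
Letting $V\uparrow\mathbb Z^3$ finishes the proof. The limit may be taken inside $F$ because all clusters are $\phi$-almost surely finite. $\square$

*Proof of Theorem 2.3(ii).* Fix a small $\delta>0$. Set
$$
r=\lfloor n^{(1-\delta)/(1+\eta)}\rfloor,\qquad R=\Lambda_{2r}\setminus\Lambda_r,\qquad X=|K_0\cap R|.
$$
By $(\mathsf H_\eta)$, we have $\phi[X]=r^{2-\eta+o(1)}$ and $\tau(\mathbf 1_R,\mathbf 1_R)\le r^{5-\eta+o(1)}$. The probability that four points are connected is at most their spin correlation, so Lebowitz' inequality gives
$$
\phi[X^3]\le3\,\phi[X]\,\tau(\mathbf 1_R,\mathbf 1_R).
$$

Put $s_0=\phi[X]/(2\pi_r)$. By Theorem 2.1,
$$
s_0\ge r^{5/2-\eta-o(1)}=n^{(1-\delta)D-o(1)}.
$$
Since $\phi[X>0]\le\pi_r$, we have $\phi[X\mathbf 1_{X\ge s_0}]\ge\phi[X]/2$. Hölder's inequality then gives
$$
\phi[|K_0|\ge s_0]\ge\Big(\frac{(\phi[X]/2)^3}{\phi[X^3]}\Big)^{1/2}\ge r^{-(1+\eta)/2-o(1)}=n^{-1/2+\delta/2-o(1)}.
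$$

By Theorem 2.1, this is much larger than $\phi[K_0\not\subset\Lambda_n]\le\pi_n$. The volume of a subset of $\Lambda_n$ lies in one of $O(\log n)$ dyadic ranges. So, for large $n$, there is an $s\ge s_0$ with
$$
\phi\big[s\le|K_0|<2s,\ K_0\subset\Lambda_n\big]\ge n^{-1/2+\delta/3}.
$$
For this $s$, Proposition 4.1 applies with $\theta\ge e^{-2}n^{-1/2+\delta/3}$. Summing over $y\in\partial\Lambda_n$ and using $L_n\le C\log n$, we get, for large $n$,
$$
\phi\big[0\leftrightarrow\partial\Lambda_n,\ |K_0\cap\Lambda_{2n}|\le s_0\big]\le Cn^2\exp(-n^{\delta/4})\le n^{-10}.
$$
It remains to choose $\delta$ with $\delta D<\varepsilon$. $\square$

### 4.5. Proof of Theorem 2.4

Call a cluster *spanning* if it is counted by $N_n$.

*The number of spanning clusters.* Let $s$ be a volume bound at scale $n$. A spanning cluster contains a vertex $x\in\Lambda_n$ connected to $x+\partial\Lambda_n$. Unless the translate to $x$ of the event in (2.1) occurs, the cluster has more than $s$ vertices in $\Lambda_{3n}$. Each of these vertices is connected to distance $\lfloor n/2\rfloor$. Therefore
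$$
\phi[N_n]\le\frac{|\Lambda_{3n}|\,\pi_{\lfloor n/2\rfloor}}s+|\Lambda_n|\,n^{-10}.
$$
Theorems 2.1 and 2.3 now give both bounds on $\phi[N_n]$. For the second, note that $\frac52-D=\frac{7\eta}{2+2\eta}$.

*The two-arm event.* We show that
$$
\phi[A_2(3n)]\le C\sqrt{\frac{\pi_n\,\phi[N_n]\log n}{n^3}}+Cn^{-10}.\tag{4.7}
$$
The argument is that of Aizenman, Kesten and Newman [AKN], in the form given in [GGR, C]. As in [H, P], we run it conditionally on the spins. We include the proof in order to keep the factor $\pi_n$.

Let $\mathbb P$ be the Edwards–Sokal coupling of $\omega\sim\phi$ with the spins $\sigma$. Let $\mathcal E$ be the set of edges of $\Lambda_n$ whose endpoints have equal spins. Given $\sigma$ and the states of all other edges, the edges of $\mathcal E$ are independently open with probability $p$. For a cluster $K$, set
$$
H(K)=\sum_{f\in\mathcal E:\ f\cap K\ne\emptyset}(p-\omega_f).
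$$

For an edge $f$ of $\Lambda_n$, close $f$ and count the clusters that contain an endpoint of $f$ and meet $\partial\Lambda_{2n}$. Call this number $i_f\in\{0,1,2\}$. It does not depend on $\omega_f$, and
$$
\sum_{K\text{ spanning}}H(K)=\sum_{f\in\mathcal E}\Big(p(1-\omega_f)\,i_f-(1-p)\,\omega_f\mathbf 1_{i_f\ge1}\Big).
$$
When $i_f\le1$, the summand has conditional mean zero. When $i_f=2$, its conditional mean is $p(1-p)$. Given $\omega$, two distinct clusters carry the same spin with probability $1/2$. Hence
$$
\mathbb E\Big[\sum_{K\text{ spanning}}H(K)\Big]=p\sum_{f\in E(\Lambda_n)}\mathbb P[f\in\mathcal E,\ \omega_f=0,\ i_f=2]\ge\frac p2\,|E(\Lambda_n)|\,\phi[A_2(3n)].\tag{4.8}
$$

For the upper bound, condition on $\sigma$ and on the edges outside $\mathcal E$. Explore the cluster of $x\in\Lambda_n$ by revealing, one at a time, the edges of $\mathcal E$ that touch its current component. The revealed states form an initial segment of an i.i.d. Bernoulli sequence, and at most $6|K_x\cap\Lambda_n|$ edges are revealed. By Hoeffding's inequality, the sum of the first $k$ variables $p-\omega_f$ exceeds $\sqrt{10k\log n}$ with probability at most $n^{-20}$.

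A union bound over $x$ and $k$ shows that, outside an event of probability $Cn^{-14}$,
$$
\sum_{K\text{ spanning}}H(K)\le C\sqrt{\log n}\sum_{K\text{ spanning}}\sqrt{|K\cap\Lambda_n|}\le C\sqrt{N_nM_n\log n},
$$
where $M_n$ is the number of vertices of $\Lambda_n$ connected to $\partial\Lambda_{2n}$. On the exceptional event, the sum is at most $2|E(\Lambda_n)|$. Since $\phi[M_n]\le|\Lambda_n|\pi_n$, the Cauchy–Schwarz inequality and (4.8) give (4.7).

Finally, insert Theorem 2.1 and the two bounds on $\phi[N_n]$ into (4.7). The first gives $C(\log n)^{9/4}n^{-5/4}$. The second gives the decay exponent
$$
\frac12\Big(3+\frac12-\frac{7\eta}{2+2\eta}\Big)=\frac7{4+4\eta}.
$$
The event $A_2(n)$ decreases with $n$, so these bounds extend from multiples of three to all $n$. $\square$
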